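\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}

\begin{document}

\title[Einstein Manifolds of Bounded Volume]{Closed Einstein Manifolds of Bounded Volume and Unbounded Betti Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that volume does not control the Betti numbers of Einstein manifolds with negative scalar curvature. In each dimension $n\geq4$ there are closed manifolds with $\Ric=-(n-1)g$ and uniformly bounded volume for which $b_2,\ldots,b_{n-2}$ all tend to infinity. In dimension 4, the ratios of volume to Euler characteristic are dense in the whole interval allowed by the Gauss-Bonnet formula. The metrics are obtained by closing a cusp of a hyperbolic manifold with a periodic Ricci flat gravitational soliton, taken with an arbitrary number of periods.
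\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

In negative curvature, complicated topology usually requires large volume. Wang \cite{Wang} proved that only finitely many hyperbolic manifolds of a given dimension $n\geq4$ lie below a given volume, and Gromov \cite{BGS} bounded the Betti numbers of a closed manifold with sectional curvature in $[-1,0)$ by a dimensional multiple of its volume. It is natural to ask whether the Einstein equation $\Ric=-(n-1)g$ can replace the hypothesis on sectional curvature: are the Betti numbers of a closed solution bounded by any function of its volume? In dimension 4 the Gauss-Bonnet formula gives
\begin{equation}\label{GB}
\Vol(M,g)\leq\frac{4\pi^2}{3}\chi(M),
\end{equation}
and the question asks for an inequality in the opposite direction. A linear relation between the two sides was a working hypothesis in Hawking's treatment of spacetime foam \cite{Hawking}, and their ratio governs the noncollapsing estimate of Cheeger-Tian \cite{CT}.

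The known constructions are all consistent with an affirmative answer. Negative K\"ahler-Einstein manifolds of bounded volume form finitely many deformation families \cite{Demailly}, and for surfaces Noether's inequality bounds $\chi$ linearly in the volume. The metrics of Fine-Premoselli \cite{FP} and Hamenst\"adt-J\"ackel \cite{HJ} have negative sectional curvature. The Dehn fillings of Anderson \cite{Anderson} and Bamler \cite{Bamler} show that Wang's theorem itself fails for Einstein metrics. However, they attach one solid torus to each cusp of a fixed hyperbolic manifold, so that the Betti numbers stay bounded and the Euler characteristic does not change. With positive scalar curvature the situation is different, since the entire manifold may collapse. Examples with unbounded $b_2$ in dimension 4 were recently found by Ozuch \cite{Ozuch} and Li-Sun \cite{LS}. These constructions depend on an isometric torus action, which Bochner's theorem forbids when the scalar curvature is negative.

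The present paper answers the question in the negative, in every dimension $n\geq4$. We replace the solid torus of Dehn filling by a piece in which $n-2$ independent circles of the cusp degenerate in turn, as many times as desired. Its core is a small copy of a periodic Ricci flat soliton. In dimension 4 this is the Riemannian form of the solution of Myers \cite{Myers} and Korotkin-Nicolai \cite{KN}, see also \cite{KWY}, and in higher dimensions it belongs to the class constructed by Khuri-Reiris-Weinstein-Yamada \cite{KRWY}. The soliton resolves the singularity of a Kottler metric of negative mass, whose other end is asymptotic to the cusp. The same pairing of a soliton with a Kottler singularity was observed by Ozuch \cite{Ozuch} in the degeneration of his positive metrics. The main difficulty is that the periodicity of the soliton is not a symmetry of the hyperbolic manifold, so that the periods may move independently of one another. We prove that the balanced configuration is nondegenerate for any number of periods. In the cusps, the analysis follows the averaging method of \cite{Anderson,Bamler}.

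\section{Background and Setup}\label{sec2}

Throughout, $n\geq4$, $m=n-1$ and $k=n-2$. For symmetric 2-tensors let
\begin{equation}
Ph=\nabla^*\nabla h-2\mathring{R}h,
\end{equation}
with the convention $\mathring{R}g=\Ric$. We write $\delta=-\operatorname{div}$ and $\Delta=-\nabla^*\nabla$. If $\Ric=\lambda g$, then \cite{Besse}
\begin{equation}\label{commute}
\tr Ph=(\nabla^*\nabla-2\lambda)\tr h,\qquad \delta Ph=(\nabla^*\nabla-\lambda)\delta h,
\end{equation}
and a trace free, divergence free tensor solves the linearized Einstein equation exactly when $Ph=0$. On a hyperbolic $n$-manifold, Koiso's inequality \cite[Chapter 12.H]{Besse} gives $\int\langle Ph,h\rangle\geq(n-2)\int|h|^2$ for compactly supported $h$.

\subsection{The soliton}\label{2.1}
Let $\phi^1,\ldots,\phi^k$ have period $2\pi$, and set $X_i=\partial_{\phi^i}$. Over the half plane $\rho>0$, a Weyl metric \cite{ER}
\begin{equation}\label{weyl}
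g_{\cS}=e^{2\alpha}(d\rho^2+dz^2)+\sum_{i=1}^ke^{u_i}(d\phi^i)^2,\qquad \sum_{i=1}^k u_i=2\log\rho,
\end{equation}
is Ricci flat if and only if the $u_i$ are axisymmetric harmonic functions on $\R^3$ away from the $z$-axis, and
\begin{equation}\label{alpha}
\alpha_\rho=\frac\rho8\sum_i(u_{i,\rho}^2-u_{i,z}^2)-\frac1{2\rho},\qquad \alpha_z=\frac\rho4\sum_iu_{i,\rho}u_{i,z}.
\end{equation}
We call the components of $\{z:\operatorname{dist}(z,2k\Z)\in[i-1,i]\}$ the \textit{rods of type $i$}. Their endpoints, the \textit{corners}, are the integers not divisible by $k$. Each corner joins rods of two consecutive types. With $R_l=\sqrt{\rho^2+(z-l)^2}$, let
\begin{equation}
u_i=c_i+\lim_{A\to\infty}\Bigg(\frac2k\log A+\sum_{[a,b]\subset[-A,A]}\log\frac{R_a-(z-a)}{R_b-(z-b)}\Bigg),
\end{equation}
where the sum is over rods of type $i$. This is a reflection symmetric configuration of the kind treated in \cite[Section 4 and Remark 1]{KRWY}, from which we take the following facts. The limit exists, $\sum u_i-2\log\rho$ is constant, and $u_i-\frac2k\log\rho$ converges exponentially to a constant as $\rho\to\infty$, with all derivatives. The logarithmic angle defect $\lim_{\rho\to0}(\log\rho+\alpha-\frac12u_i)$ is constant along each rod of type $i$. If all defects vanish, the metric extends smoothly over the axis, with $X_i$ vanishing over the rods of type $i$. Near a corner $l$, the radii of the two collapsing circles in a smooth chart are the real and imaginary parts of $\sqrt{z-l+\sqrt{-1}\rho}$.

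The reflections in the lines $z\in k\Z$ preserve each $u_i$, hence also $\alpha$, and they permute the rods of each type transitively. Thus there are only $k$ defects. The $c_i$ and the additive constant in $\alpha$ can be chosen to remove them and to achieve $\sum u_i=2\log\rho$. The resulting complete Ricci flat manifold is the \textit{soliton} $(\cS,g_\cS)$. It admits the isometry $\iota(\rho,z,\phi)=(\rho,-z,-\phi)$. For $N\geq1$ and $\theta\in T^k$, let $\cS_{N,\theta}$ be its quotient by $(z,\phi)\mapsto(z+2kN,\phi+\theta)$.

By \eqref{alpha}, $\alpha-\frac{1-k}{2k}\log\rho$ converges exponentially as well. Taking suitable constant multiples $r,x_1,\ldots,x_k,x_m$ of $\rho^{m/2k},\phi^1,\ldots,\phi^k,z$, we find that $g_\cS$ approaches the Kasner metric
\begin{equation}\label{kasner}
dr^2+\sum_{i=1}^mr^{2p_i}dx_i^2,\qquad p_1=\cdots=p_k=\frac2m,\quad p_m=\frac2m-1,
\end{equation}
faster than any power of $r$. With $\hat r=\max(r,1)$, periodicity then gives
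\begin{equation}\label{bounds}
|X_i|\leq C_1\hat r,\qquad|\nabla X_i|\leq C_1,\qquad|\Rm|\leq C_1\hat r^{-2},\qquad C_1=C_1(n).
\end{equation}

\subsection{The cohomogeneity-one metrics}
Suppose that $\sum_{i=1}^m p_i=\sum_{i=1}^m p_i^2=1$. On $(0,\infty)\times\R^m$ define
\begin{equation}
g_p=dt^2+\sum_{i=1}^m\ell_i^2dy_i^2,\qquad\ell_i=w^{1/m}\left(\frac2m\tanh\frac{mt}2\right)^{p_i-1/m},\qquad w=\frac{\sinh mt}m.
\end{equation}
For $n=4$ these are the metrics of Linet and Tian \cite{Linet,Tian}. We have $\prod\ell_i=w$, and the principal curvatures $\kappa_i=\ell_i'/\ell_i$ satisfy
\begin{equation}\label{kappa}
w\kappa_i=p_i+\frac{\cosh mt-1}m,\qquad(w\kappa_i)'=mw,\qquad\sum_{i\ne j}\kappa_i\kappa_j=m(m-1).
\end{equation}
The last two identities say that $\Ric=-mg_p$. Moreover $\ell_i=t^{p_i}(1+O(t^2))$ as $t\to0$, and $\ell_i=\gamma_ie^t(1+O(e^{-mt}))$ as $t\to\infty$, with constants $\gamma_i>0$. Two cases will be used. In the \textit{singular case} $p$ is given by \eqref{kasner}. In the \textit{regular case} $p=(1,0,\ldots,0)$ and $y_1$ has period $2\pi$; this is the smooth metric on $\R^2\times\R^{n-2}$ used in \cite{Anderson,Bamler}.

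Write a $y$-independent tensor in the orthonormal frame $\partial_t,\ell_i^{-1}\partial_{y_i}$, with diagonal entries $h_0,h_1,\ldots,h_m$. The curvature operator is diagonal, with sectional curvatures $K_{ij}=-\kappa_i\kappa_j$ and $K_{0i}=-\ell_i''/\ell_i$. Therefore
\begin{equation}
Ph=-w^{-1}(wh')'+Wh,
\end{equation}
where $W$ is the symmetric endomorphism with quadratic form $\sum_{i\geq1}|\nabla_ih|^2-2\langle\mathring Rh,h\rangle$. Using $\Ric=\lambda g$ with $\lambda=-m$, this equals
\begin{align}\label{W}
\begin{split}
\langle Wh,h\rangle={}&2\Big(\sum_i\kappa_i(h_i-h_0)\Big)^2-2\lambda h_0\Big(nh_0+2\sum_i(h_i-h_0)\Big)\\
&+2\sum_{i<j}(\kappa_i-\kappa_j)^2h_{ij}^2+2\sum_i\Big(3\kappa_i^2+\sum_j\kappa_j^2+2K_{0i}\Big)h_{0i}^2,
\end{split}
\end{align}
with all indices running from 1 to $m$. The same formula applies to the two asymptotic models. For the Kasner metric $\lambda=0$ and $\kappa_i=p_i/r$, so with $s=\log r$ we obtain $r^2P=-\partial_s^2+W_0$, where
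\begin{equation}\label{W0}
\langle W_0h,h\rangle=2\Big(\sum_ip_i(h_i-h_0)\Big)^2+2\sum_{i<j}(p_i-p_j)^2h_{ij}^2+2\sum_i(1+p_i)^2h_{0i}^2.
\end{equation}
For the hyperbolic cusp $\kappa_i=1$, and $P=-\partial_t^2-m\partial_t+W_\infty$ with
\begin{equation}
\langle W_\infty h,h\rangle=2\Big(\sum_ih_i\Big)^2+2mh_0^2+2n\sum_ih_{0i}^2.
\end{equation}
In particular, $W_0$ and $W_\infty$ are constant and nonnegative.

\section{Statement of Results}\label{sec3}

Our main result is the failure of any volume bound for the Betti numbers.

\begin{theorem}\label{main}
For each $n\geq4$ there is a constant $V_n$ with the following property. Given any $b$, there is a closed orientable $n$-manifold $(M,g)$ such that
\begin{equation}
\Ric_g=-(n-1)g,\qquad\Vol(M,g)\leq V_n,\qquad b_j(M)\geq b\quad\text{for all }2\leq j\leq n-2.
\end{equation}
\end{theorem}

This will follow from a filling theorem. Let $X$ be an orientable complete hyperbolic $n$-manifold of finite volume whose cusp cross-sections are tori. We call $X$ \textit{$K$-symmetric} if it has a distinguished cusp and a finite group $G$ of isometries with two properties. First, $G$ preserves the distinguished cusp and acts on its cross-section $\R^m/\Lambda$ as the group generated by $\xi\mapsto-\xi$ and the translations in $K^{-1}\Lambda$. Second, the stabilizer of any other cusp acts on its cross-section by maps with linear part $\pm I$. Such manifolds exist for all $n$ and all odd $K$, as shown in Section \ref{6.2}.

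\begin{theorem}\label{filling}
There is $K_0=K_0(n)$ such that the following holds. Let $X$ be $K$-symmetric with $K\geq K_0$, and let $N$ be any positive multiple of $K$. Then for all large $L$ there are closed orientable manifolds $(M_{N,L},g_{N,L})$ with $\Ric=-(n-1)g_{N,L}$ and
\begin{equation}\label{betti}
b_j(M_{N,L})\geq N-1,\qquad2\leq j\leq n-2.
\end{equation}
As $L\to\infty$ they converge to $X$ in the pointed smooth topology, and their volumes converge to $\Vol(X)$. If $n=4$, then $\chi(M_{N,L})=\chi(X)+2N$.
\end{theorem}

It is essential here that $K_0$ does not depend on $N$, so that a single $X$ serves for every $N$. Allowing $X$ to vary shows that \eqref{GB} is the only bound on the ratio of volume to Euler characteristic.

\begin{theorem}\label{ratio}
As $(M,g)$ ranges over closed orientable 4-manifolds with $\Ric_g=-3g$, the ratios $\Vol(M,g)/\chi(M)$ form a dense subset of $[0,4\pi^2/3]$.
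\end{theorem}

A sequence of manifolds converges to $\mathbb H^n$ \textit{in the sense of Benjamini-Schramm} if, for all $R,\eta>0$, the points whose $R$-ball is $(1+\eta)$-bilipschitz to that of $\mathbb H^n$ occupy a fraction of the volume tending to 1. For hyperbolic manifolds of dimension $n\geq4$ this forces $b_j/\Vol$ to converge to the $L^2$-Betti number of $\mathbb H^n$, see \cite{ABBG}. Einstein manifolds do not share this property.

\begin{theorem}\label{BS}
For each $n\geq4$ there are closed Einstein $n$-manifolds converging to $\mathbb H^n$ in the sense of Benjamini-Schramm, for which $b_j/\Vol\to\infty$ whenever $2\leq j\leq n-2$.
\end{theorem}

\section{Nondegeneracy of the Models}\label{sec4}

In this section we show that $P$ has no relevant kernel on the spaces of Section \ref{sec2}. For the soliton the problem will be reduced to a linear system for the displacements of the corners, which we treat first. The letter $c$ in an exponent denotes a small positive constant that may change from line to line.

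\subsection{The corner equations}
Set $c_{il}=1$ or $-1$ if the corner $l$ is the left or right endpoint, respectively, of a rod of type $i$, and $c_{il}=0$ otherwise. Then
\begin{equation}\label{uz}
u_{i,z}=-\sum_l\frac{c_{il}}{R_l}.
\end{equation}

\begin{proposition}\label{corner}
Let $(a_l)$ be a $2kN$-periodic real sequence indexed by the corners, such that $c_{il}a_l$ sums to zero over a period for each $i$. If
\begin{equation}\label{balance}
\sum_{i=1}^k\sum_{l'\ne l}c_{il}c_{il'}\frac{a_{l'}-a_l}{|l-l'|}=0\qquad\text{for every corner }l,
\end{equation}
then $(a_l)$ is constant.
\end{proposition}

\begin{proof}
Fix a type $i$ and a number $y>0$. List the endpoints of the rods of type $i$ in increasing order as $z_q$, $q\in\Z$, and put $L_q=z_{q+1}-z_q$. Consider periodic sequences on these points, with the inner product given by summation over a period, and define
\[
(Ca)_q=\sum_{q'}(-1)^{q-q'}e^{-y|z_q-z_{q'}|}a_{q'},\qquad d=C\mathbf 1,\qquad D=\operatorname{diag}(d).
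\]
We claim that $\langle(C-D)a,a\rangle\geq0$, with equality only for constant $a$.

First, $d>0$. Indeed $d_q=A_q^++A_q^--1$, where the alternating sums $A_q^\pm=\sum_{j\geq0}(-1)^je^{-y|z_{q\pm j}-z_q|}$ are positive. Each $z_q$ is exchanged with one of its two neighbors by the reflection in a point of $k\Z$, and this reflection preserves the configuration. If the neighbor is $z_{q+1}$, then
\[
A_q^+=1-e^{-yL_q}A_{q+1}^+=1-e^{-yL_q}A_q^-,
\]
so $d_q=(1-e^{-yL_q})A_q^->0$. The other case is symmetric.

Next let $b=Ca$. The function $\sum_q(-1)^qa_qe^{-y|z-z_q|}$ solves $f''=y^2f$ between the points $z_q$. At $z_q$ it has the value $(-1)^qb_q$, and its derivative jumps by $-2y(-1)^qa_q$. Hence $a=Jb$, where
\[
(Jb)_q=\frac{b_q\cosh yL_q+b_{q+1}}{2\sinh yL_q}+\frac{b_q\cosh yL_{q-1}+b_{q-1}}{2\sinh yL_{q-1}}.
\]
The symmetric operator $J=C^{-1}$ is strictly diagonally dominant, and so positive definite. Since $Jd=\mathbf 1$, for every $b$ we have
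\begin{equation}\label{square}
\langle(D^{-1}-J)b,b\rangle=\sum_q\frac{d_qd_{q+1}}{2\sinh yL_q}\left(\frac{b_q}{d_q}-\frac{b_{q+1}}{d_{q+1}}\right)^2.
\end{equation}
Thus $0<J\leq D^{-1}$, which gives $C\geq D$. If equality holds for $a$, then $b=Ca=Da$ satisfies $Jb=D^{-1}b$, and \eqref{square} shows that $a$ is constant. This proves the claim.

For fixed $i$ and $l$, the numerators in \eqref{balance} are periodic in $l'$ with mean zero, so they have bounded partial sums. Summation by parts therefore justifies inserting $|l-l'|^{-1}=\int_0^\infty e^{-y|l-l'|}dy$ and exchanging sum and integral. Multiplying \eqref{balance} by $a_l$ and summing over a period gives
\[
\sum_{i=1}^k\int_0^\infty\langle(C_i-D_i)a,a\rangle\,dy=0,
\]
where the subscript records the type. By the claim, $a$ is constant on the endpoints of each type. Consecutive types share corners, so these constants agree.
\end{proof}

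\subsection{The soliton}

\begin{proposition}\label{soliton}
There is $K_0(n)$ such that the following holds for all $K\geq K_0$, all $N$ and all $\theta$. Let $h$ be a smooth solution of $Ph=0$ on $\cS_{N,\theta}$ with $|h|=O(r^{-c})$. If $h$ is invariant under $\iota$ and under rotation of each $\phi^i$ by $2\pi/K$, then $h=0$.
\end{proposition}

\begin{proof}
Elliptic estimates on local covers give $|\nabla^jh|=O(r^{-c-j})$. The level sets of $r$ have area $O(r)$, so we may integrate by parts.

\textit{Reduction to invariant tensors.} Let $h'$ be a Fourier component of $h$ for the $T^k$-action, of nonzero frequency. Then $|\cL_{X_i}h'|\geq K|h'|$ for some $i$. Since $|\cL_{X_i}h'|\leq|X_i||\nabla h'|+2|\nabla X_i||h'|$, the bounds \eqref{bounds} yield, for $K>2C_1$,
\[
\frac{(K-2C_1)^2}{C_1^2}\int\hat r^{-2}|h'|^2\leq\int|\nabla h'|^2=2\int\langle\mathring Rh',h'\rangle\leq C(n)\int\hat r^{-2}|h'|^2.
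\]
Hence $h'=0$ once $K\geq K_0(n)$. Thus $h$ is $T^k$-invariant, and may be regarded as a tensor on $\cS_{N,0}$. There the sign changes $\phi^i\mapsto-\phi^i$ are isometries commuting with $\iota$, so we may assume that $h$ is even or odd under each of them. It is odd under at most two, which leaves three cases. In all of them, \eqref{commute} and the maximum principle give $\tr h=0$ and $\delta h=0$. In particular $h$ solves the linearized vacuum equations.

We will use the following observation. Suppose that $h=\cL_Zg_\cS$ away from the axis, where $Z$ is bounded and tends to zero at infinity. Then $\nabla^*\nabla Z=0$, because $h$ is trace free and divergence free. So $|Z|^2$ is bounded and subharmonic off a set of codimension two, hence subharmonic everywhere, and $Z=0$.

\textit{Case 1: $h$ is odd in $\phi^i$ and $\phi^j$.} Write $h=fe^{(u_i+u_j)/2}d\phi^id\phi^j$. Away from the axis the equation takes the form $\Delta f=Vf$. One solution is $f_0=e^{(u_i-u_j)/2}$, since the corresponding tensor is trace free, divergence free, and locally equal to $\frac12\cL_{\phi^jX_i}g_\cS$. As $u_i-u_j$ is harmonic, $V=\Delta f_0/f_0=\frac14|\nabla(u_i-u_j)|^2\geq0$. Therefore $|h|^2$ is subharmonic, and $h=0$.

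\textit{Case 2: $h$ is odd in $\phi^i$ only.} Write $h=2e^{u_i}A\,d\phi^i$, where $A$ is a 1-form on the half plane. The linearized equation states that $\rho e^{u_i}{\star}dA$ is constant, with $\star$ taken in the orbit space metric. Near a rod of another type $dA$ is bounded and $\rho\to0$. So the constant vanishes and $A=d\psi$. We have $|\psi_z|\leq|h||\partial_z|/|X_i|=O(r^{p_m-p_i})$, so the period of $A$ vanishes and $\psi$ is periodic. By $\iota$-invariance we may take $\psi$ odd in $z$, and then $\psi=O(r^{p_m-p_i})$. Now $h=\cL_Zg_\cS$ with $Z=\psi X_i$, and $|Z|=O(r^{p_m})\to0$. Near the axis $|A|\leq C/|X_i|$, so $\psi$ grows at most like $|\log|X_i||$ and $Z$ is bounded. The observation gives $h=0$.

\textit{Case 3: $h$ is even in every angle.} Write
\[
h=h_B+2\sum_ib_ie^{u_i}(d\phi^i)^2,\qquad B=\sum_ib_i,
\]
where $h_B$ is a variation of the orbit space metric $g_B$. We first put $h$ in Weyl form. The variation of $\rho=\prod|X_i|$ is $\rho B$. The vacuum equations say that $\rho$ is $g_B$-harmonic, so the variation of $dz=\pm{\star}d\rho$ is closed. Call it $d\dot z$. Then
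\[
\partial_z\dot z=\partial_\rho(\rho B)+O(|h|)=O(r^{-c}).
\]
As in Case 2, it follows that $\dot z$ is periodic, and that it may be taken odd in $z$, in which case $\dot z\to0$ at infinity. Define
\[
Z=\rho B\,\partial_\rho+\dot z\,\partial_z.
\]

To examine $Z$ at the axis, consider the smooth surface $\Sigma$ fixed by all the sign changes. It consists of copies of the orbit space reflected across the rods. The function $\zeta=z+\sqrt{-1}\rho$, extended by reflection, is a conformal coordinate on $\Sigma$ near the interior of a rod, and $\varpi=\sqrt{\zeta-l}$ is one near a corner $l$. Since $h_B$ and the $b_i$ are smooth on $\Sigma$, so is $\dot\zeta=\dot z+\sqrt{-1}\rho B=Z(\zeta)$. Thus $Z$ is smooth across the open rods. The linearized Cauchy-Riemann equation for $\zeta$ reads $\bar\partial Z^{1,0}=\mu$, where $\mu$ is the smooth Beltrami differential of the trace free part of $h_B$. Let $a_l$ be the value of $\dot z$ at the corner $l$. The $(1,0)$-part of $Z-a_l\partial_z$ is
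\[
\frac{\dot\zeta-a_l}{2\varpi}\,\partial_\varpi.
\]
It is bounded near the corner and solves the same $\bar\partial$-equation, so it is smooth there. A smooth reflection invariant field on $\Sigma$ defines a smooth $T^k$-invariant field on $\cS$, by Whitney's theorem on even functions. Hence $Z$ is smooth on $\cS$ away from the corners, and $Z-a_l\partial_z$ is smooth near the corner $l$.

By construction $h-\cL_Zg_\cS$ varies neither $\rho$ nor the conformal class of $g_B$. Therefore
\begin{equation}\label{weylform}
h-\cL_Zg_\cS=2\dot\alpha g_B+\sum_iv_ie^{u_i}(d\phi^i)^2,\qquad v_i=2b_i-Z(u_i),
\end{equation}
where the $v_i$ are harmonic on $\R^3$ off the axis and $\dot\alpha$ solves the linearization of \eqref{alpha}. The $v_i$ are periodic, tend to zero as $\rho\to\infty$, and are bounded near the open rods. Near a corner $l$, adding $a_l\cL_{\partial_z}g_\cS$ to \eqref{weylform} produces a smooth tensor, so $v_i+a_lu_{i,z}$ is bounded. By \eqref{uz}, the only singularities of $v_i$ are the poles $c_{il}a_l/R_l$. The $z$-average of $v_i$ is affine in $\log\rho$ and tends to zero, so the total charge $\sum c_{il}a_l$ in a period vanishes. The series $\sum_lc_{il}a_l/R_l$ then converges and is $O(\rho^{-1})$, by summation by parts. Liouville's theorem gives
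\begin{equation}\label{poles}
v_i=\sum_l\frac{c_{il}a_l}{R_l}.
\end{equation}

At a point over the corner $l$, the smooth tensor just mentioned is invariant under rotation of each of the two normal planes. It thus restricts to a multiple of the metric on each of them. The two multiples agree, since the restriction to $\Sigma$ is pure trace. They are the values of $v_i+a_lu_{i,z}$ at the corner, for the two types $i$ that meet there. In other words
\[
\sum_ic_{il}\,(v_i+a_lu_{i,z})\big|_{\rho=0,\,z=l}=0.
\]
In view of \eqref{uz} and \eqref{poles} this is \eqref{balance}. By Proposition \ref{corner} the $a_l$ are all equal, and they vanish because $\dot z$ is odd. Hence $Z$ is smooth and $v_i=0$. Then $\dot\alpha$ is constant by \eqref{alpha}, and it vanishes since smoothness requires $2\dot\alpha=v_i$ on a rod of type $i$. We conclude that $h=\cL_Zg_\cS$.

Finally, $\operatorname{div}Z=\frac12\tr h=0$, so $Z$ has no flux through the level sets of $\rho$. Thus $B$ has a zero on each of them. Since $|\partial_zB|\leq Cr^{p_m-1}$ and $|\rho\partial_\rho|\leq Cr$, we obtain $|Z|=O(r^{p_m})\to0$. The observation gives $h=0$.
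\end{proof}

\subsection{The cohomogeneity-one metrics}

\begin{proposition}\label{ode}
Let $h$ be a bounded $y$-independent solution of $Ph=0$ for $g_p$, with $|h|\to0$ as $t\to\infty$. In the regular case assume that $h$ is smooth at $t=0$. In the singular case assume that $h_{0i}=0$ for $i\geq1$, and that $h=a+O(t^c)$ and $th'=O(t^c)$ as $t\to0$, for some $a\in\ker W_0$. Then $h=0$.
\end{proposition}

\begin{proof}
A bounded function $f(t)\geq0$ with $(wf')'\geq0$ and $f(\infty)=0$ must vanish. Indeed, if $wf'$ were negative somewhere, then $f$ would diverge at least logarithmically as $t\to0$. By \eqref{W} and \eqref{commute}, this applies to $h_{ij}^2$ for $1\leq i<j\leq m$ and to $(\tr h)^2$. It also applies to $|\delta h|^2$ once this is known to be bounded, which is clear in the regular case. In the singular case
\[
\delta h=-f\,dt,\qquad f=h_0'-\sum_i\kappa_i(h_i-h_0),
\]
and $f=O(t^{c-1})$ by \eqref{W0}. The equation $\Delta f=(m+\sum\kappa_i^2)f$ has a regular singular point at $t=0$ with exponents $\pm1$, so $f=O(t)$.

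Thus $h$ is trace free and divergence free. In particular $w\ell_ih_{0i}$ is constant, and boundedness forces $h_{0i}=0$. So $h$ is diagonal, with
\begin{equation}\label{div}
h_0'=\sum_i\kappa_i(h_i-h_0).
\end{equation}
By \eqref{W}, \eqref{div} and \eqref{kappa} we have $(wh_i')'=2w\kappa_ih_0'+2mwh_0=2(w\kappa_ih_0)'$, that is
\[
wh_i'=2w\kappa_ih_0+q_i
\]
for constants $q_i$. Put $q=\sum q_i$. Summing and using $\tr h=0$ gives $(w^2h_0)'=-qw$, whose only bounded solution is $h_0=-q/(1+\cosh mt)$. Boundedness of $h_i$ then requires $q_i=p_iq$. Multiplying \eqref{div} by $w$ and letting $t\to0$ gives $\sum p_ih_i(0)=h_0(0)=-q/2$. Therefore
\[
0=\sum_ip_ih_i(\infty)=-\frac q2+q\Big(1-\frac2m\Big)\int_0^\infty\frac{\cosh mt-1}{w(\cosh mt+1)}\,dt=-\frac qm,
\]
since the integral equals $\frac12$. Hence $h_0=0$, and the $h_i$ are constant and so vanish.
\end{proof}

\section{Existence of the Fillings}\label{sec5}

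In this section we construct the metrics of Theorem \ref{filling}. The data $X$, $G$, $K$ and $N$ are fixed, and constants may depend on them but not on $L$. We write $a\asymp b$ when $a/b$ lies between two positive constants.

\subsection{The approximate solution}
Choose a $G$-invariant family of disjoint cusp neighborhoods, each of the form
\[
\big((-\infty,0]\times\R^m/\Lambda,\ d\tau^2+e^{2\tau}|d\xi|^2\big).
\]

Consider first the distinguished cusp, with $p$ as in \eqref{kasner}. Let $\beta_i$ be the period of $x_i$ for $i\leq k$, let $\beta_m$ be the increment of $x_m$ under $z\mapsto z+2k$, and set $\lambda_i=\gamma_i\beta_i$. Fix a basis $E_1,\ldots,E_m$ of $\Lambda$, with Gram-Schmidt orthonormalization $f_1,\ldots,f_m$. For $i\leq k$ choose
\[
e_i\in E_{i+1}+\Z E_1+\cdots+\Z E_i\qquad\text{with}\qquad e_i=L\lambda_if_i+O(1),
\]
and put $e_m=E_1$. These vectors again form a basis of $\Lambda$. Let $\nu$ be the unit normal to $e_1,\ldots,e_k$ with $d=\langle e_m,\nu\rangle>0$. As the covolume of $\Lambda$ is fixed, $d\asymp L^{-k}$. The linear map $\Phi$ sending the standard basis to $e_1/(L\lambda_1),\ldots,e_k/(L\lambda_k),\nu$ is orthogonal up to $O(L^{-1})$. Define
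\begin{equation}
\varepsilon=\frac d{\lambda_mNL}\asymp L^{-m},\qquad e^{-T}=\frac{\varepsilon^{1-2/m}}L\asymp L^{1-m},
\end{equation}
and relate the three coordinate systems by
\begin{equation}
t=\varepsilon r,\qquad y_i=\varepsilon^{1-p_i}x_i,\qquad\tau=t-T,\qquad\xi=e^T\Phi(\gamma_1y_1,\ldots,\gamma_my_m).
\end{equation}
For $i\leq k$, translation by $e_i$ becomes $\phi^i\mapsto\phi^i+2\pi$. Translation by $e_m$ becomes $(z,\phi)\mapsto(z+2kN,\phi+\theta)$ for some $\theta=\theta(L)$. We may therefore replace the cusp by the compact part $\{t\leq T\}$ of $\cS_{N,\theta}$. On it we use the metric $\varepsilon^2g_\cS$ for $t\leq\sqrt\varepsilon$, the metric $g_p$ for $2\sqrt\varepsilon\leq t\leq T-1$, and the hyperbolic metric near $t=T$, interpolating with cutoff functions of $t$. In the first transition region the two metrics differ by $O(\varepsilon)$, and in the second by $O(L^{-1})$. The same holds for all derivatives, at the scales $\sqrt\varepsilon$ and 1 respectively.

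The remaining cusps are filled as in \cite{Anderson}. In each choose a primitive lattice vector $e$ with $|e|\asymp L$, so that the collection of pairs $\pm e$ is $G$-invariant. Take $p=(1,0,\ldots,0)$, let $\Phi$ be an orthogonal map sending the first basis vector to $e/|e|$, and put $e^T=|e|/(2\pi\gamma_1)$. The same formulas for $\tau$ and $\xi$ attach a solid torus with the smooth metric $g_p$, and we interpolate on $T-1\leq t\leq T$.

This defines a closed orientable manifold $M=M_{N,L}$ with a metric $g$. We call the attached pieces \textit{caps}. Since $K$ divides $N$, the translations in $K^{-1}\Lambda$ are isometries of the soliton, while $\xi\mapsto-\xi$ acts as $\iota$. Hence $G$ acts isometrically on $(M,g)$. Note that $T\asymp\log L$ in each cap, and that $S=-\log\varepsilon\asymp\log L$.

Let $\sigma=\min(\max(t,\varepsilon),1)$ on the distinguished cap and $\sigma=1$ elsewhere. Then $|\nabla^j\Rm|\leq C_j\sigma^{-2-j}$. Fix a H\"older exponent $\varsigma\in(0,1)$. For each $x\in M$, pull back by the exponential map to a ball in $T_xM$ whose radius is a small fixed multiple of $\sigma(x)$. Measure tensors there in the scale invariant $C^{j,\varsigma}$ norm, in which pointwise norms are taken with $g$ and each derivative is weighted by $\sigma(x)$. Let $\|h\|_2$ be the supremum over $x$ of the $C^{2,\varsigma}$ norms of $h$, and let $\|h\|_0$ be the supremum of the $C^{0,\varsigma}$ norms of $\sigma(x)^2h$. The Schauder estimate
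\begin{equation}\label{schauder}
\|h\|_2\leq C\big(\|Ph\|_0+\sup|h|\big)
\end{equation}
holds uniformly in $L$. On the Ricci flat region $t\leq\sqrt\varepsilon$ we have $\sigma^2\leq\varepsilon$, so altogether
\begin{equation}\label{error}
\|\Ric_g+mg\|_0\leq CL^{-1}.
\end{equation}

\subsection{The linear estimate}
Because \eqref{error} is polynomially small, we can afford a logarithmic loss in the inverse of $P$.

\begin{proposition}\label{linear}
For large $L$, every $G$-invariant tensor satisfies $\|h\|_2\leq C(\log L)^2\|Ph\|_0$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence $L\to\infty$ with $G$-invariant tensors such that
\[
\|h\|_2=1,\qquad\eta:=\|Ph\|_0=o\big((\log L)^{-2}\big).
\]
We pass to subsequences freely, and show that $\sup|h|\to0$, in contradiction with \eqref{schauder}. In a cap, let $\bar h$ be the average of $h$ over translations of the cross-sectional torus. This is defined for $r\geq1$ in the distinguished cap, and everywhere in the others. The diameters of the tori and the gradient bound give
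\begin{equation}\label{osc}
|h-\bar h|\leq Ce^{t-T}\quad(1\leq t\leq T),\qquad|h-\bar h|\leq Cr^{2/m-1}\quad(\varepsilon\leq t\leq1).
\end{equation}
The second bound concerns the distinguished cap. In the other caps the first bound holds down to $t=0$.

\textit{The hyperbolic region.} On $1\leq t\leq T$, comparison with the cusp metric and averaging give
\[
\bar h''+m\bar h'-W_\infty\bar h=O(e^{-t}+e^{t-T}+\eta).
\]
By the maximum principle, the components of $\bar h$ in the positive eigenspaces of $W_\infty$ are $O(e^{-ct}+e^{c(t-T)}+\eta)$. For the component in the kernel, multiply by $e^{mt}$ and integrate from $t=1$. This shows that its derivative is $O(e^{-t}+e^{t-T}+\eta)$. Since $\eta T\to0$, there is a constant tensor $A$ such that, uniformly on $[1,T]$,
\begin{equation}\label{hypneck}
h=A+O(e^{-ct}+e^{c(t-T)})+o(1).
\end{equation}
On compact subsets of $X$, the tensors $h$ converge to a bounded solution of $Ph=0$ with bounded gradient. As $X$ has finite volume, cutting off and applying Koiso's inequality shows that this limit vanishes. Comparing with \eqref{hypneck} far down each cusp gives $A=0$.

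In a cap other than the distinguished one, $\bar h$ now converges on bounded $t$-intervals to a smooth bounded solution for $g_p$ that decays at infinity. It vanishes by Proposition \ref{ode}. Hence $h\to0$ uniformly outside the distinguished cap.

\textit{The Kasner region.} In the distinguished cap let $s=\log r\in[0,S]$. Comparison with \eqref{kasner} and averaging give
\[
\bar h_{ss}-W_0\bar h=O(e^{-s}+e^{s-S}+\eta).
\]
The components in the positive eigenspaces of $W_0$ are again $O(e^{-cs}+e^{c(s-S)}+\eta)$. Let $a_L+b_Ls$ be the tangent line at $s=S/2$ to the component in $\ker W_0$. Integrating twice from $S/2$, and using $\eta S^2\to0$ and \eqref{osc}, we obtain uniformly on $[0,S]$
\begin{equation}\label{kasneck}
h=a_L+b_Ls+O(e^{-cs}+e^{c(s-S)})+o(1).
\end{equation}
In particular $a_L$ and $Sb_L$ are bounded. Assume that $a_L\to a$ and $a_L+Sb_L\to a'$.

On compact $t$-intervals in $(0,\infty)$, $\bar h$ converges to a bounded solution for $g_p$. It decays at infinity by \eqref{hypneck}, and its $0i$-components vanish by $\iota$-invariance. By \eqref{kasneck} it equals $a'+O(t^c)$ as $t\to0$, and the corresponding derivative estimate follows by interpolation. Proposition \ref{ode} shows that this limit is zero. Hence $a'=0$, that is
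\begin{equation}\label{slope}
Sb_L\to-a.
\end{equation}

\textit{The soliton region.} Rescale the metric and $h$ by $\varepsilon^{-2}$, and assume that $\theta(L)\to\theta$. Then $h$ converges locally to a solution $u$ of $Pu=0$ on $\cS_{N,\theta}$, with the symmetries required in Proposition \ref{soliton}. By \eqref{kasneck} and interpolation, $u=a+O(r^{-c})$ and $\nabla_{\partial_r}u=O(r^{-1-c})$. The $T^k$-average $\tilde u$ of $u$ is a solution with the same asymptotics, and it is defined on every $\cS_{N,\theta(L)}$.

Apply Green's formula to $h$ and $\tilde u$ on the region $s\leq S/2$, where the rescaled metric is exactly $g_\cS$. The interior term is bounded by $C\eta\int\hat r^{-2}\leq C\eta S$. The level sets of $r$ have area asymptotic to $c_0r$ with $c_0>0$, so up to sign the boundary term is $c_0\langle b_L,a\rangle+O(e^{-cS})$. It follows that
\[
S\langle b_L,a\rangle=O(\eta S^2+Se^{-cS})\to0.
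\]
Together with \eqref{slope} this gives $a=0$. Thus $u$ decays, and $u=0$ by Proposition \ref{soliton}.

All the local limits now vanish, and so do the limits of $a_L$ and $Sb_L$. By \eqref{hypneck} and \eqref{kasneck}, $h\to0$ uniformly on $M$.
\end{proof}

\subsection{The Einstein metric}
We use the Bianchi gauge, as in \cite{Biquard,Anderson}. Let $\mathcal B_g=\delta_g+\frac12d\tr_g$, and consider
\begin{equation}
F(h)=\Ric_{g+h}+m(g+h)+\delta^*_{g+h}\mathcal B_gh.
\end{equation}
With $E=\Ric_g+mg$ we have
\[
F(h)=E+\tfrac12Ph+\tfrac12(E\circ h+h\circ E)+Q(h),
\]
where $Q(0)=0$ and $\|Q(h)-Q(h')\|_0\leq C(\|h\|_2+\|h'\|_2)\|h-h'\|_2$ on a ball of fixed radius. The operator $P$ is elliptic, self-adjoint, and commutes with $G$. By Proposition \ref{linear} it is invertible on $G$-invariant tensors, with inverse of norm $O((\log L)^2)$. Since $L^{-1}(\log L)^4\to0$, the contraction principle and \eqref{error} give a solution of $F(h)=0$ with
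\begin{equation}\label{small}
\|h\|_2\leq CL^{-1}(\log L)^2.
\end{equation}
It is smooth by elliptic regularity. Set $g_{N,L}=g+h$.

It remains to show that $\omega=\mathcal B_gh$ vanishes. The usual maximum principle is not available, because the Ricci curvature of $g_{N,L}$ is not yet known to be negative near the soliton. We use instead the inequality
\begin{equation}\label{hardy}
\int_M\sigma^{-2}f^2\leq C(\log L)^2\int_M\big(|\nabla f|^2+f^2\big).
\end{equation}
On $\varepsilon\leq t\leq1$ the volume form is comparable to $t\,dt\,dy$, so there \eqref{hardy} follows from
\[
\int_0^Sf^2ds\leq CS\int_{S-1}^Sf^2ds+CS^2\int_0^Sf_s^2ds.
\]
The contribution of $r\leq1$ is bounded by that of $1\leq r\leq2$ and the Dirichlet integral, by the Poincar\'e inequality on $\{r\leq2\}\subset\cS_{N,\theta}$, which is uniform in $\theta$. Elsewhere $\sigma=1$.

Applying the Bianchi operator of $g_{N,L}$ to $F(h)=0$ gives $\nabla^*\nabla\omega=\Ric(\omega)$ in that metric, where $\Ric=-mg_{N,L}-\delta^*\omega$. Moreover $|\delta^*\omega|\leq C\sigma^{-2}\|h\|_2$. Integrating, and using \eqref{small} and \eqref{hardy} with $f=|\omega|$, we find
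\[
\int\big(|\nabla\omega|^2+m|\omega|^2\big)\leq C\|h\|_2\int\sigma^{-2}|\omega|^2\leq CL^{-1}(\log L)^4\int\big(|\nabla\omega|^2+|\omega|^2\big).
\]
For large $L$ this forces $\omega=0$. Hence $\Ric=-mg_{N,L}$, which completes the existence part of Theorem \ref{filling}.

\section{Topology and Volume}\label{sec6}

Here we finish the proof of Theorem \ref{filling}, exhibit the required hyperbolic manifolds, and deduce Theorems \ref{main}, \ref{ratio} and \ref{BS}.

\subsection{The remaining claims of Theorem \ref{filling}}
The metrics $g$ converge to the hyperbolic metric on compact subsets of $X$. By \eqref{small} and elliptic regularity, so do the $g_{N,L}$. For fixed $\tau_0<0$, the part $\tau\leq\tau_0$ of a cap has volume at most $Ce^{m\tau_0}+o(1)$, the soliton region contributing $O(\varepsilon^{n-1})$. Therefore $\Vol(g_{N,L})\to\Vol(X)$.

For $0\leq a\leq N-2$, let $\Gamma_a$ be the semicircle in the half plane joining the axis points $z=2ka$ and $z=2k(a+1)$, and let $\Gamma'_a$ be its translate by $k$. These arcs lie over a single period of $\cS_{N,\theta}$, and within the cap when $L$ is large. The endpoints of $\Gamma_a$ lie on rods of type 1, and those of $\Gamma_a'$ on rods of type $k$. Fix $2\leq j\leq n-2$. Over $\Gamma_a$, let $\phi^1,\ldots,\phi^{j-1}$ vary and set the other angles to zero. This gives a closed submanifold $Y_a\cong S^2\times T^{j-2}$. Over $\Gamma'_a$, let $\phi^j,\ldots,\phi^k$ vary instead, obtaining $Y_a'\cong S^2\times T^{n-j-2}$.

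The arcs $\Gamma_a$ and $\Gamma'_b$ cross once if $b\in\{a-1,a\}$, and are disjoint otherwise. Over a crossing, $Y_a$ and $Y_b'$ meet transversely in one point. The intersection matrix $(Y_a\cdot Y_b')$ is thus triangular with diagonal entries $\pm1$. So the $N-1$ classes $[Y_a]$ are independent in $H_j(M;\mathbb Q)$, which proves \eqref{betti}.

When $n=4$, the Euler characteristic of the distinguished cap is the number of fixed points of its $T^2$-action, namely the number $2N$ of corners. The other caps and the boundary tori have Euler characteristic zero. Hence $\chi(M)=\chi(X)+2N$, and Theorem \ref{filling} is proved.

\subsection{Symmetric hyperbolic manifolds}\label{6.2}
Equip $\Z^{n+1}$ with the form $-x_0^2+x_1^2+\cdots+x_n^2$, and let $\Pi(q)$ be the principal congruence subgroup of level $q$ in $O^+(n,1;\Z)$. For odd $K$ set $X_K=\mathbb H^n/\Pi(3K)$. By Minkowski's lemma, an integer matrix of finite order that is congruent to $I$ modulo 3 equals $I$. So $X_K$ is a manifold of finite volume, and it is orientable because determinants are congruent to 1 modulo 3. The linear part of an element fixing a primitive null vector $v$ is its action on the positive definite lattice $v^\perp/\Z v$. For elements of $\Pi(3)$ this is trivial by the same lemma, so all cusp cross-sections are tori.

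We distinguish the cusp $v=(1,1,0,\ldots,0)$. Its translations are
\[
\tau_x(u)=u+\langle u,v\rangle x-\langle u,x\rangle v-\tfrac12|x|^2\langle u,v\rangle v,
\]
where $x$ lies in the span of the last $m$ basis vectors. Let $\Lambda_0\subset\Z^m$ be the lattice of vectors with $|x|^2$ even. For odd $q$ we have $\tau_x\in\Pi(q)$ exactly when $x\in q\Lambda_0$. Let $G$ be the group of isometries of $X_K$ generated by the $\tau_x$ with $x\in3\Lambda_0$ and by $\jmath=\operatorname{diag}(1,1,-1,\ldots,-1)$. It acts on the distinguished cusp in the required way.

A lift of an element of $G$ is congruent to $I$ or $\jmath$ modulo 3. Suppose that it fixes a primitive null vector, and let $A$ be its linear part. In the first case $A=I$. In the second case $A^2=I$, and comparing characteristic polynomials gives
\[
(x-1)^2\det(xI-A)\equiv(x-1)^2(x+1)^m\pmod3,
\]
so $A=-I$. Thus $X_K$ is $K$-symmetric.

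\subsection{Theorems \ref{main}, \ref{ratio} and \ref{BS}}
Fix one odd $K\geq K_0(n)$ and put $V_n=\Vol(X_K)+1$. Given $b$, choose a multiple $N>b$ of $K$ and then take $L$ large. Theorem \ref{filling} now gives Theorem \ref{main}.

Next let $n=4$. The Gauss-Bonnet formula for finite volume hyperbolic manifolds gives $\Vol(X_K)=\frac{4\pi^2}3\chi(X_K)$. Taking $N=aK$ and letting $L\to\infty$, we see that the closure of the set of ratios contains the numbers
\begin{equation}\label{dense}
\frac{4\pi^2}3\left(1+\frac{2aK}{\chi(X_K)}\right)^{-1},\qquad a=1,2,\ldots
\end{equation}
The group $3\Lambda_0/3K\Lambda_0$ injects into $\Pi(3)/\Pi(3K)$, so $\chi(X_K)\geq K^3\chi(X_1)$. Hence $K/\chi(X_K)\to0$, and the numbers \eqref{dense} become dense in $[0,4\pi^2/3]$ as $K\to\infty$. Together with \eqref{GB}, this proves Theorem \ref{ratio}.

Lastly, let $K$ run through the powers of 3. The $X_K$ form a tower of regular covers of $X_1$ whose groups have trivial intersection. Their injectivity radius therefore tends to infinity uniformly over each compact subset of $X_1$, so they converge to $\mathbb H^n$ in the sense of Benjamini-Schramm. For each $K\geq K_0$ choose a multiple $N$ of $K$ with $N-1\geq K\Vol(X_K)$. Choose also a compact set containing all but a fraction $1/K$ of the volume of $X_K$. For large $L$, its $K$-neighborhood embeds in $M_{N,L}$ with the two metrics differing by at most $1/K$ in $C^3$, and the total volumes differ by at most 1. The resulting manifolds converge to $\mathbb H^n$ in the same sense, and by \eqref{betti} they satisfy $b_j/\Vol\to\infty$ for $2\leq j\leq n-2$. This proves Theorem \ref{BS}.

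\end{document}
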